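# Arbitrarily small Seshadri constants on a fixed threefold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demailly asked whether the Seshadri constants of all ample line bundles on a given smooth projective variety have a positive lower bound. We show that the answer is no. We construct a smooth rational threefold $X$ and a point $x\in X$ such that every positive rational number is the Seshadri constant at $x$ of an ample line bundle on $X$. Every smooth complex projective variety of dimension at least three has a smooth birational model with the same property.

## 1. Introduction

We work over $\mathbb C$. Curves are reduced and irreducible, and line bundles are written additively. For an ample line bundle $L$ on a smooth projective variety $X$, put
$$\varepsilon(L,x)=\inf_{C\ni x}\frac{L\cdot C}{\operatorname{mult}_xC},\qquad \varepsilon(L)=\inf_{x\in X}\varepsilon(L,x),\qquad \varepsilon(X)=\inf_{L\text{ ample}}\varepsilon(L).$$
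Seshadri's criterion says that $\varepsilon(L)>0$. In the paper introducing these constants, Demailly asked whether the bound is uniform in $L$ ([De, Question 6.9]; see also [Mu, §2.2]).

**Question (Demailly).** Is $\varepsilon(X)>0$ for every smooth projective variety $X$?

### Previous results

Miranda showed that for each $\delta>0$ there is a surface carrying an ample line bundle with $\varepsilon(L,x)<\delta$. Viehweg observed that products give such examples in all higher dimensions [EL, §3]. Bauer found such examples on blow-ups of any surface of Picard number one [Ba, Proposition 3.3]. Most recently, Hanumanthu and Parameswaran [HP] proved that for any smooth projective surface and any rational $r>0$, some blow-up carries an ample line bundle with $\varepsilon(L,x)=r$. In all these results the variety depends on $\delta$ or $r$.

There are also positive results. At a very general point, $\varepsilon(L,x)\ge 1/\dim X$ [EKL]. Ample bundles of the form $K_X+(\text{nef})$ satisfy a lower bound depending only on the dimension [BS], so $\varepsilon(X)>0$ when $-K_X$ is nef. On a surface, bounded negativity of the blow-up at $x$ gives a uniform lower bound at $x$ [B+12].

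Over fields that are not algebraically closed, where closed points can have unbounded degree, Garge and Pramanik [GP] gave examples with $\varepsilon(X)=0$. To my knowledge, no complex projective variety with $\varepsilon(X)=0$ was known in any dimension.

### New results

**Theorem 1.** *There are a smooth rational projective threefold $X$ and a point $x\in X$ with the following property. For every rational $r>0$ and every real $R>0$ there is an ample line bundle $L$ on $X$ such that*
$$\varepsilon(L,x)=r\qquad\text{and}\qquad \varepsilon(L,y)\ge R\quad\text{for all }y\ne x .$$
*In particular $\varepsilon(X)=0$, and Demailly's question has a negative answer.*

Call a point $w$ of a smooth projective variety *universal* if every positive rational number equals $\varepsilon(L,w)$ for some ample line bundle $L$.

**Theorem 2.** *Let $d\ge3$.*

1. *For every smooth projective variety $W$ of dimension $d$ there is a birational morphism $W'\to W$ from a smooth projective variety that has a universal point.*
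2. *There is a smooth projective $d$-fold with ample canonical bundle that has a universal point.*

Thus the question has a negative answer in every birational class of dimension at least three. We do not settle the case of surfaces. A universal point on a surface would contradict the bounded negativity conjecture (§6).

### The idea

The starting point is Steffens's computation of the Seshadri constant of a general principally polarized abelian surface [St, Proposition 2]. Multiplication by $2$ sends the six Weierstrass points of a genus two curve to a single point, so the image curve has multiplicity six there. This curve bounds the Seshadri constant from above, and intersecting other curves with it shows that the bound is exact.

We use multiplication by $k$ on a rational elliptic surface. It sends the $k$-torsion points lying on a given section to the zero section. Contracting the zero section gathers them into one point of multiplicity $m=k^2-1$.

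The resulting curve has self-intersection $m^2-1$, which is too positive to give a small Seshadri constant. A base change of degree $n$ produces $n$ copies of the singular point. If we blow up *all but one* of them, the self-intersection becomes $m^2-n$, which is negative for large $n$.

The surfaces obtained in this way have unbounded Picard number. The new step is to place all of them in one threefold, as the preimages of $(-1)$-curves on a fixed surface. We then gain positivity by twisting with bundles from the base, as Miranda does. Base change of rational elliptic surfaces, and families of curves through common torsion points, were used to construct negative curves in [B+13, §4].

We will use the following elementary fact:
$$H\text{ globally generated and } H\cdot C>0\quad\Longrightarrow\quad H\cdot C\ge\operatorname{mult}_yC\ \text{ for all }y\in C. \tag{1}$$
To see it, take the morphism defined by $H$, and pull back a hyperplane that contains the image of $y$ but not the image of $C$.

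## 2. The threefold

### 2.1. An elliptic surface

Take a general pencil of plane cubics. It has nine distinct base points $p_0,\dots,p_8$. All its members are integral, since the non-integral cubics have codimension two. In particular no three base points are collinear.

Let $Y$ be the blow-up of the nine points, with exceptional curves $e_0,\dots,e_8$, and let $h$ be the pullback of the class of a line. The class $F=3h-\sum e_i=-K_Y$ defines an elliptic fibration with integral fibres. Its smooth locus is a group scheme with zero section $e_0$. For $k\ge2$, let $\Gamma_k$ be the image of the section $e_1$ under multiplication by $k$. This is again a section, so $\Gamma_k^2=-1$ by adjunction.

On the generic fibre, $\Gamma_k-e_0\sim k(e_1-e_0)$. Since all fibres are integral, $\Gamma_k\sim(1-k)e_0+ke_1+cF$ for some integer $c$. The equation $\Gamma_k^2=-1$ gives $c=k(k-1)$. Hence
$$\Gamma_k\cdot F=1,\qquad \Gamma_k\cdot e_0=k^2-1,\qquad \Gamma_k\cdot h=3k(k-1),\qquad \Gamma_k\cdot(h-e_2)=2k(k-1). \tag{2}$$

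Since $\Gamma_2\cdot e_0=3$, we can fix a point $t\in\Gamma_2\cap e_0$. Let $F_t$ be the elliptic fibre through $t$. The section $e_1$ meets $F_t$ in a $2$-torsion point, so
$$t\in\Gamma_j\quad\text{for every even }j\ge2. \tag{3}$$

### 2.2. A first map to the line

Let $\varphi:Y\to B=\mathbb P^1$ be the projection from $p_2$, given by $|h-e_2|$. It has connected fibres, and by (2) it has degree $2k(k-1)$ on $\Gamma_k$. Choose the coordinate on $B$ so that $\varphi(e_0)=\infty$. Then
$$\varphi^*(\infty)=\ell+e_0,$$
where $\ell$ is the strict transform of the line $p_0p_2$.

Let $\sigma:Y\to Y_0$ contract $e_0$ to a point $p$. The map $\varphi$ descends to $\varphi_0:Y_0\to B$. The fibre of $\varphi_0$ over $\infty$ is the smooth curve $\ell_0=\sigma(\ell)$.

### 2.3. A second map to the line

Let $\Lambda\in|h|$ be very general. It is smooth, it meets $F_t$ and every $\Gamma_j$ transversally, and it avoids the countably many points $F_t\cap\Gamma_j$. In particular $t\notin\Lambda$.

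The system $|F+h|$ is base point free, and $(F+h)^2=7$. A very general member $G$ meets $F_t+\Lambda$ transversally in seven smooth points, none of which lies on any $\Gamma_j$. Let $T\to Y$ be the blow-up of these seven points. We keep the names $F_t$, $\Lambda$ and $t$ on $T$, and write $D_j\subset T$ for the preimage of $\Gamma_j$.

The pencil spanned by $G$ and $F_t+\Lambda$ defines a morphism
$$\psi:T\to B\qquad\text{with}\qquad\psi^*(\infty)=F_t+\Lambda .$$
By (2), (3) and our choices, the following holds.

**(A)** The curve $D_j$ is a $(-1)$-curve. The map $\psi|_{D_j}$ has degree $3j(j-1)+1$ and is unramified over $\infty$. If $j$ is even, its fibre over $\infty$ consists of $t$ and the $3j(j-1)$ transverse intersection points of $D_j$ with $\Lambda$.

We may still replace $\psi$ by $\psi+c$ with $c\in\mathbb C$. Avoiding countably many values of $c$, we arrange the following.

**(B)** No point of $B\setminus\{\infty\}$ is both a critical value of one of the maps $\varphi$, $\varphi|_{\Gamma_k}$ $(k\ge2)$ and a critical value of one of the maps $\psi$, $\psi|_{D_j}$ $(j\ge2)$.

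### 2.4. Definition of $X$

A fibre product of two smooth varieties over $B$ is smooth if the two maps have no common critical value. By (B), and because $\varphi_0$ is smooth over $\infty$, the threefold
$$X_0=Y_0\times_BT$$
is smooth. It is connected because $\varphi_0$ has connected fibres. It contains the smooth curve $Z=\{p\}\times\Lambda$ and the point $(p,t)\notin Z$. Define
$$X=\operatorname{Bl}_ZX_0,\qquad x=(p,t)\in X .$$
Let $E$ be the exceptional divisor, and let $\rho:X\to Y_0$ and $\pi:X\to T$ be the projections. The pair $(X,x)$ is now fixed.

The projection from $p_3$, together with $\varphi_0$, gives a birational morphism $Y_0\to\mathbb P^1\times B$ over $B$. By base change we get a birational morphism $X\to\mathbb P^1\times T$. Composing with the birational morphisms $T\to Y\to Y_0\to\mathbb P^1\times B$ gives a birational morphism
$$X\longrightarrow(\mathbb P^1)^3. \tag{4}$$
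In particular $X$ is rational.

### 2.5. Line bundles on $X$

Every $N\in\operatorname{Pic}Y$ is uniquely of the form $N=\sigma^*N_0-be_0$ with $N_0\in\operatorname{Pic}Y_0$, and then $b=N\cdot e_0$. Define a homomorphism
$$\lambda:\operatorname{Pic}Y\to\operatorname{Pic}X,\qquad\lambda(N)=\rho^*N_0-bE .$$

**Lemma 3.** *If $N$ has positive degree on every curve contracted by $\varphi$, then $\lambda(N)$ is $\pi$-ample.*

*Proof.* The fibres of $\pi$ are one-dimensional. It therefore suffices to show that $\lambda(N)$ has positive degree on each component of each fibre $\pi^{-1}(s)$ [La, Theorem 1.7.8].

If $\psi(s)\ne\infty$, the fibre is identified with $\varphi^{-1}(\psi(s))$, and $\lambda(N)$ restricts to $N$.

If $\psi(s)=\infty$ and $s\notin\Lambda$, the fibre is $\ell_0\times\{s\}$ and misses $E$. The degree is $N_0\cdot\ell_0=N\cdot(\ell+e_0)>0$.

If $s\in\Lambda$, then $\ell_0\times\{s\}$ meets $Z$ in the reduced point $(p,s)$, and the fibre has two components. One is the fibre of $E\to Z$ over $(p,s)$, on which the degree is $b=N\cdot e_0>0$. The other is the strict transform of $\ell_0\times\{s\}$, on which the degree is $N_0\cdot\ell_0-b=N\cdot\ell>0$. ∎

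## 3. Singular curves through $x$

Call an integer $k>1$ *admissible* if it is prime to $6$. Fix such a $k$ and put
$$m=k^2-1,\qquad a=2k(k-1),\qquad n=3m(m-1)+1,\qquad\Gamma=\Gamma_k\subset Y,\qquad D=D_m\subset T .$$
Then $m$ is even and $n>m^2$. The maps $\varphi:\Gamma\to B$ and $\psi:D\to B$ have degrees $a$ and $n$. By (A) and (B), the fibre products
$$S_0=Y_0\times_BD,\qquad\widehat S=Y\times_BD,\qquad\widehat C=\Gamma\times_BD$$
are smooth. The two surfaces are connected, since $\varphi$ and $\varphi_0$ have connected fibres. The projection $q:\widehat S\to Y$ is finite of degree $n$, and $\widehat C=q^*\Gamma$.

**The curve $\widehat C$ is irreducible.** By (A) and (B), the covers $\Gamma\to B$ and $D\to B$ have disjoint branch loci, and hence so do their Galois closures. The intersection of the two Galois extensions of $\mathbb C(B)$ is then everywhere unramified, so it equals $\mathbb C(B)$. The extensions are therefore linearly disjoint, and $\mathbb C(\Gamma)\otimes_{\mathbb C(B)}\mathbb C(D)$ is a field. Since $\widehat C$ is flat over $B$, it is irreducible.

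**The surface over $D$.** Let $S=\pi^*D\subset X$. Let $t,t_1,\dots,t_{n-1}$ be the points of $D$ over $\infty$, so that $D\cap\Lambda=\{t_1,\dots,t_{n-1}\}$.

By (A), the surface $S_0\subset X_0$ meets $Z$ transversally at the points $(p,t_i)$. Hence $S$ is the blow-up of $S_0$ at these $n-1$ points, and $E|_S$ is the sum of the exceptional curves.

On the other hand, $S_0\to Y_0$ is étale over $p$. So $\widehat S$ is the blow-up of $S_0$ at all $n$ points $(p,t),(p,t_1),\dots,(p,t_{n-1})$. We obtain a morphism
$$\beta:\widehat S\to S,$$
which is the blow-up of the single point $x$. Its exceptional curve $\hat e=e_0\times\{t\}$ is mapped isomorphically onto $e_0$ by $q$.

Define
$$C=C_k=\beta(\widehat C)\subset S\subset X .$$
Note that $\pi(C)=D$. The curve $D$ maps onto $\Gamma_m\subset Y$, on which $\varphi$ is nonconstant. So the morphism (4) does not contract $C$.

**Lemma 4.**

1. *The curve $C$ is smooth away from $x$, and $\operatorname{mult}_xC=m$.*
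2. *For $N\in\operatorname{Pic}Y$ we have $\lambda(N)|_S=\beta_*q^*N$ and $\lambda(N)\cdot C=n(N\cdot\Gamma)+m(N\cdot e_0)$.*
3. *We have $\lambda(\Gamma)|_S=\mathcal O_S(C)$, and $C^2=m^2-n<0$ on $S$.*
4. *If $A$ is ample on $Y$, then $\lambda(A)|_S$ is ample.*
5. *There is a line bundle $Q$ on $X$ with $Q\cdot C=1$.*

*Proof.* (1) The smooth curve $\widehat C$ is the strict transform of $C$ under $\beta$. Moreover
$$\widehat C\cdot\hat e=q^*\Gamma\cdot\hat e=\Gamma\cdot e_0=m .$$

(2) Write $N=\sigma^*N_0-be_0$. Since $\beta^*(E|_S)=q^*e_0-\hat e$, we have
$$\beta^*(\lambda(N)|_S)=q^*N+b\hat e .$$
Applying $\beta_*$ gives the first formula. Intersecting with $\widehat C=q^*\Gamma$ gives the second.

(3) Apply (2) with $N=\Gamma$.

(4) The bundle $q^*A$ is ample, since $q$ is finite. For every curve $C'\subset S$ we have $\beta_*q^*A\cdot C'=q^*A\cdot\beta^*C'>0$. Also $(\beta_*q^*A)^2=nA^2+(A\cdot e_0)^2>0$. The Nakai–Moishezon criterion applies.

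(5) The map $C\to D$ has degree $a$, and $D^2=-1$. Together with (2) this gives
$$\mathcal O_X(S)\cdot C=-2k(k-1),\qquad\lambda(F)\cdot C=n+m=3m^2-2m+1 .$$
We have $m\equiv0\pmod{k-1}$ and $m\equiv-1\pmod k$. So the second number is congruent to $1$ modulo $k-1$ and to $6$ modulo $k$. Since $k-1$ is even and $k$ is prime to $6$, the two degrees are coprime. A suitable integral combination of $\mathcal O_X(S)$ and $\lambda(F)$ therefore has degree one on $C$. ∎

For example, $k=5$ gives $m=24$, $a=40$ and $n=1657$. In this case one can take $Q=\lambda(F)+42S$.

## 4. Proof of Theorem 1

**Proposition 5.** *Let $k$ be admissible, and let $H$ be a very ample line bundle on $X$. There is an ample line bundle $L_k$ on $X$ such that*
$$L_k\cdot C_k=1\qquad\text{and}\qquad L_k\cdot C'\ge H\cdot C'\quad\text{for every curve }C'\ne C_k .$$

*Proof.* We keep the notation of §3. Steps 1 and 2 construct a line bundle $P$ that has degree zero on $C$ and is uniformly positive on all other curves.

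*Step 1: curves in $S$.* Choose an ample $A$ on $Y$. Put $A_S=\lambda(A)|_S$, which is ample by Lemma 4(4), and $c=A_S\cdot C>0$. Define
$$M=\lambda\big((n-m^2)A+c\,\Gamma\big).$$
The curve $\Gamma$ is not contained in a fibre of $\varphi$, so it meets every fibre component nonnegatively. By Lemma 3, $M$ is $\pi$-ample. By Lemma 4(3),
$$M|_S=(n-m^2)A_S+c\,C .$$
Since $C^2=m^2-n$ and $n-m^2\ge1$, it follows that
$$M\cdot C=0,\qquad M\cdot C'\ge A_S\cdot C'\quad\text{for all curves }C'\subset S\text{ with }C'\ne C. \tag{5}$$

*Step 2: curves not in $S$.* Since $M$ is $\pi$-ample, there is an ample $H_T$ on $T$ such that $A_X=M+\pi^*H_T$ is ample [La, Proposition 1.7.10]. Put $\mu=H_T\cdot D>0$ and
$$P=A_X+\mu S=M+\pi^*(H_T+\mu D).$$
The first expression gives $P\cdot C'\ge A_X\cdot C'$ for every curve $C'\not\subset S$.

Since $D^2=-1$, we have $(H_T+\mu D)\cdot D=0$. The second expression therefore shows that $P$ and $M$ have the same degree on every curve in $S$.

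Choose $\eta>0$ such that $A_X-\eta H$ and $A_S-\eta H|_S$ are both nef. Using (5), we obtain
$$P\cdot C=0,\qquad P\cdot C'\ge\eta\,H\cdot C'\quad\text{for all curves }C'\subset X\text{ with }C'\ne C. \tag{6}$$

*Step 3: degree one.* Take $Q$ as in Lemma 4(5), and choose $s>0$ such that $Q+sH$ is nef. Choose an integer $\nu$ with $\nu\eta\ge s+1$, and set
$$L_k=Q+\nu P .$$
By (6), $L_k\cdot C=1$. For every curve $C'\ne C$,
$$L_k\cdot C'\ge(\nu\eta-s)\,H\cdot C'\ge H\cdot C' .$$
Since $H\cdot C\ge1$, these two statements show that $(H\cdot C)L_k-H$ is nef. So a positive multiple of $L_k$ is the sum of a nef and an ample bundle, and $L_k$ is ample. ∎

*Proof of Theorem 1.* By Proposition 5 and (1), every curve $C'\neq C_k$ satisfies $L_k\cdot C'\ge\operatorname{mult}_yC'$ at each of its points $y$. The curve $C_k$ has degree one, has multiplicity $k^2-1$ at $x$, and is smooth elsewhere. Therefore
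$$\varepsilon(L_k,x)=\frac1{k^2-1},\qquad\varepsilon(L_k,y)\ge1\quad\text{for }y\ne x .$$

Given $r$ and $R$, let $b$ be the denominator of $r$. Choose $k\equiv1\pmod{6b}$ so large that $r(k^2-1)\ge R$. Then $k$ is admissible and $r(k^2-1)$ is a positive integer. The ample line bundle $L=r(k^2-1)L_k$ has the required properties. ∎

By (1), the bundle $sL_k$ is not globally generated for $1\le s<k^2-1$. So there is no positive integer $s$ such that $sL$ is globally generated for every ample $L$ on $X$.

## 5. Proof of Theorem 2

Fix $d\ge3$ and a point $z\in(\mathbb P^1)^{d-3}$. Put
$$V=X\times(\mathbb P^1)^{d-3},\qquad v=(x,z),$$
and identify $C_k$ with $C_k\times\{z\}\subset V$.

**Lemma 6.** *Let $g:V'\to V$ be a finite surjective morphism from a smooth projective variety, and suppose that $g$ is étale at a point $v'\in g^{-1}(v)$. If $g^{-1}(C_k)$ is irreducible for every admissible $k$, then $v'$ is universal.*

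*Proof.* Let $\delta=\deg g$, and let $r>0$ be rational with denominator $b$. Choose $k>1$ with $k\equiv1\pmod{6b\delta}$, and put $m=k^2-1$. Then $m\ge\delta$, and $rm/\delta$ is an integer. With $H$ and $L_k$ as in Proposition 5, consider the ample line bundle
$$L'=g^*\big(L_k\boxtimes\mathcal O(1,\dots,1)\big).$$

Let $C'=g^{-1}(C_k)_{\rm red}$. Since $g$ is étale at $v'$, we have $\operatorname{mult}_{v'}C'=m$. The map $g$ is flat, and it is étale at the generic point of $C'$. So $C'\to C_k$ has degree $\delta$, and $L'\cdot C'=\delta$.

Let $C''\ne C'$ be any other curve through $v'$. If its projection to $(\mathbb P^1)^{d-3}$ is nonconstant, then $L'\cdot C''\ge\operatorname{mult}_{v'}C''$, by (1) and the nefness of $L_k$. Otherwise $g(C'')$ is a curve in $X\times\{z\}$ different from $C_k$. In that case Proposition 5 and (1) give
$$L'\cdot C''\ge g^*\mathrm{pr}_X^*H\cdot C''\ge\operatorname{mult}_{v'}C'' .$$

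Since $\delta/m\le 1$, we conclude that $\varepsilon(L',v')=\delta/m$. The bundle $(rm/\delta)L'$ has Seshadri constant $r$ at $v'$. ∎

### Proof of Theorem 2(1)

The morphism (4) gives a birational morphism
$$u=(u_1,\dots,u_d):V\to(\mathbb P^1)^d$$
that contracts no $C_k$. Write $u_i=[\xi_i:\xi_i']$.

Fix a very ample bundle $\mathcal O_W(1)$, and put $U=H^0(W,\mathcal O_W(d))$. For a very general element $(f_1,f_1',\dots,f_d,f_d')\in U^{2d}$, define $W'\subset W\times V$ by the equations
$$f_i\,\xi_i+f_i'\,\xi_i'=0\qquad(i=1,\dots,d). \tag{7}$$
Each equation is a general member of a base point free linear system. By Bertini's theorem, $W'$ is smooth of pure dimension $d$. The projection $g:W'\to V$ is surjective, because $d$ ample divisors on $W$ always meet.

*(a) The map $g$ is finite.* Let $\Delta\subset U^d$ be the closed set of $d$-tuples whose common zero locus has positive dimension. If $(s_1,\dots,s_d)\in\Delta$, there is an index $i$ such that $\{s_1=\dots=s_{i-1}=0\}$ has pure dimension $d-i+1$ and $s_i$ vanishes on one of its components.

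Vanishing on a given positive-dimensional subvariety imposes at least $d+1$ linear conditions on $U$. Indeed, take two linear forms whose ratio is nonconstant on the subvariety. The $d+1$ monomials of degree $d$ in these forms remain independent there. It follows that $\operatorname{codim}\Delta\ge d+1$.

At each point of $(\mathbb P^1)^d$, the equations (7) define a surjective linear map $U^{2d}\to U^d$. So the set of pairs in $U^{2d}\times(\mathbb P^1)^d$ that give an element of $\Delta$ has codimension at least $d+1$, and it cannot dominate $U^{2d}$. Hence the projective morphism $g$ has finite fibres and is finite.

*(b) The map $g$ is étale over $v$.* The fibre $g^{-1}(v)$ is the intersection of $d$ general members of $|\mathcal O_W(d)|$, so it is reduced. A finite morphism between smooth schemes of the same pure dimension is flat, so $g$ is étale along this fibre.

*(c) Each $g^{-1}(C_k)$ is irreducible.* Fix $k$, and let $\widetilde C$ be the normalization of $C_k$. Reorder the indices so that $u_1,\dots,u_s$ are constant on $C_k$ and the others are not. Then $s\le d-1$.

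On $W\times\widetilde C$, the first $s$ equations (7) cut out $W_s\times\widetilde C$, where $W_s\subset W$ is smooth and connected of dimension $d-s\ge1$. The remaining $d-s$ equations are general members of base point free systems of ample divisors on $W_s\times\widetilde C$. By Bertini's theorem and the connectedness of ample divisors in dimension at least two, they cut out a smooth connected curve. This curve surjects onto $g^{-1}(C_k)$, which is therefore irreducible.

There are countably many $k$, so a very general choice in $U^{2d}$ works for all of them.

*(d) $W'$ is irreducible, and $W'\to W$ is birational.* By (a), every connected component of $W'$ surjects onto $V$, so it meets the connected set $g^{-1}(C_5)$. Hence $W'$ is connected. Being smooth, it is irreducible. It surjects onto $W$ because $u$ is surjective.

Let $W^\circ\subset W$ be the dense open set where no pair $f_i,f_i'$ vanishes simultaneously. Let $V^\circ\subset V$ be a dense open set on which $u$ is injective. For $(w,y)$ in the dense open set $W'\cap(W^\circ\times V^\circ)$, the equations (7) determine $u(y)$, and hence $y$, from $w$. So $W'\to W$ is generically injective, and therefore birational.

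By Lemma 6, every point of $g^{-1}(v)$ is universal. ∎

### Proof of Theorem 2(2)

Choose a very ample $H_V$ on $V$ such that $K_V+H_V$ is ample. A very general divisor in $|2H_V|$ is smooth, avoids $v$, and meets every $C_k$ transversally. Let $g:V'\to V$ be the double cover branched along it.

The variety $V'$ is smooth, $K_{V'}=g^*(K_V+H_V)$ is ample, and $g$ is étale over $v$. The double cover $g^{-1}(C_k)\to C_k$ is simply branched at some smooth point of $C_k$, so it is irreducible. Lemma 6 applies. ∎

## 6. Dimension two

We recall the known argument [B+12] that relates the surface case to bounded negativity. Let $y$ be a point of a smooth projective surface. Suppose that every curve on the blow-up at $y$ has self-intersection at least $-b$, where $b\geq 0$. Let $L$ be ample, and let $C$ be a curve of multiplicity $m$ at $y$. The Hodge index theorem gives $C^2\le(L\cdot C)^2$, so
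$$m^2\le C^2+b\le(b+1)(L\cdot C)^2 .$$
Hence $\varepsilon(L,y)\ge(b+1)^{-1/2}$ for every ample $L$.

The bounded negativity conjecture predicts that such a $b$ always exists. If it holds, then three is the smallest dimension in which a universal point can occur.
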